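\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\usepackage{thmtools}
\usepackage{thm-restate}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{lem}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{cor}[thrm]{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thrm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thrm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Nil}{\mathrm{Nil}}
\newcommand{\Sol}{\mathrm{Sol}}
\DeclareMathOperator{\Cay}{Cay}

\title[Rational growth of 3-manifold groups]{Three-manifold groups virtually have rational growth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{3-manifold group, rational growth, almost convex group, horoball}
\subjclass[2020]{20F65, 20F67, 57K30}

\begin{document}

\begin{abstract}
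We prove that the fundamental group of every compact $3$-manifold has a finite index subgroup whose growth series is rational for some finite generating set. For orientable manifolds the whole group has this property, except possibly when a prime summand is a closed Seifert manifold with hyperbolic base. The main case is that of graph manifolds and mixed manifolds, where we use horoballs of finite depth to make the JSJ tori convex. The same construction completes the classification of the closed orientable prime $3$-manifolds with almost convex fundamental group.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The question of which $3$-manifold groups have rational growth has been studied one geometry at a time since Cannon settled it for closed hyperbolic manifolds \cite{Can84}. Rationality is known for virtually abelian groups \cite{Ben83}, for geometrically finite hyperbolic groups \cite{NS95,AC16}, for nilpotent lattices in $\Nil$ \cite{Sto96,DS19} and for certain families of torus bundle groups \cite{Par07,CHP22}. Putman proved it for a finite index subgroup of every $\Sol$ manifold group \cite{Put06}, and the growth of an $\widetilde{\mathrm{SL}}_2$ manifold group was studied by Shapiro \cite{Sha94}. To our knowledge the question has remained open, even up to finite index, for general manifolds with a nontrivial JSJ decomposition.

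The difficulty is that the property concerns exact distances. It depends on the generating set \cite{Sto96}, so a description of a group up to quasi-isometry does not suffice.

\begin{defn}[Rational growth]
A group $G$ has \emph{rational growth} if, for some finite symmetric generating set $S$, the series $\sum_{g\in G}\zeta^{|g|_S}$ is a rational function of $\zeta$.
\end{defn}

We answer the question up to finite index in all cases, and without passing to a subgroup in most.

\begin{restatable}{thrm}{main}\label{thm:main}
Let $M$ be a compact connected $3$-manifold. Then $\pi_1(M)$ has a finite index subgroup with rational growth. If $M$ is orientable and no prime summand of $M$ is a closed Seifert manifold with hyperbolic base orbifold, then $\pi_1(M)$ itself has rational growth.
\end{restatable}

For instance, Theorem~\ref{thm:main} applies to the closed graph manifolds that admit no nonpositively curved metric \cite{Lee95}. Their groups are not relatively hyperbolic, and none of the results above covers them. We do not know whether the finite cover can always be avoided for closed Seifert manifolds with hyperbolic base.

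For non-geometric manifolds (Definition~\ref{def:nongeom}) we obtain more. Recall that a Cayley graph is \emph{almost convex} \cite{Can87} if any two points of a sphere about the identity that are at distance at most $2$ are joined, inside the corresponding ball, by a path of uniformly bounded length.

\begin{restatable}{thrm}{nongeom}\label{thm:nongeom}
The fundamental group of a non-geometric $3$-manifold has a finite symmetric generating set for which the growth series is rational, the language of all geodesics is regular and the Cayley graph is almost convex.
\end{restatable}

A closed geometric $3$-manifold group has an almost convex Cayley graph exactly when the geometry is not $\Sol$, by work of Cannon, Floyd, Grayson and Thurston \cite{CFGT89} and of Shapiro and Stein \cite{SS95}. Theorem~\ref{thm:nongeom} supplies the remaining case.

\begin{cor}
The fundamental group of a closed orientable prime $3$-manifold $M$ has an almost convex Cayley graph if and only if $M$ is not a $\Sol$ manifold.
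\end{cor}

Our starting point is an idea of Hoda and Krishna \cite{HK23}. They cut off the horoballs of Groves and Manning \cite{GM08} at a large finite depth, and found that this makes the parabolic subgroups of a relatively hyperbolic group convex, with a metric chosen in advance, while keeping the action cocompact. We use this freedom to give the two sides of each JSJ torus the same convex square grid, so that the pieces can be glued without changing any distance. Seifert pieces are not relatively hyperbolic, and must first be sheared so that the neighbouring fibres become horizontal. The idea of shearing by a quasimorphism is due to Hagen, Russell, Sisto and Spriano \cite{HRSS}, after the nonequivariant construction of Kapovich and Leeb \cite{KL98}. We realize the shear in a locally finite graph, up to an additive error that the horoballs absorb.

The resulting graph has \emph{stable intervals} (Definition~\ref{def:stable}), but it has many orbits of vertices. The following general theorem converts it into a Cayley graph. It applies equally to actions on median graphs and Helly graphs.

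\begin{restatable}{thrm}{cayley}\label{thm:cayley}
Let $G$ be a torsion-free noncyclic group acting properly and cocompactly on a graph with stable intervals. If the action has a contracting element, then $G$ has a Cayley graph with stable intervals.
\end{restatable}

\subsection*{Structure of the paper}
Section~\ref{sec:stable} defines stable intervals and derives their consequences for Cayley graphs. In Section~\ref{sec:horoballs} we build a graph with stable intervals for each non-geometric manifold. Theorems~\ref{thm:cayley} and~\ref{thm:nongeom} are proved in Section~\ref{sec:cayley}. Section~\ref{sec:main} treats Seifert, $\Nil$ and $\Sol$ manifolds and ends with the proof of Theorem~\ref{thm:main}.

\section{Stable intervals \`a la Lang}\label{sec:stable}

Graphs are connected and, with the exception of the tree dual to a JSJ decomposition, locally finite. Edges have positive integer lengths. A \emph{$G$-graph} is a graph with a proper cocompact action of $G$. For vertices $x,m,y$ we write
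\[ \Delta(x,m,y)=d(x,m)+d(m,y)-d(x,y). \]

The next definition is a variant of one due to Lang \cite{Lan13}.

\begin{defn}\label{def:stable}
A graph has \emph{stable intervals} if for every $K$ there is an $R$ such that, whenever $\Delta(x,m,y)\le K$, some geodesic from $x$ to $y$ passes within $R$ of $m$.
\end{defn}

\begin{rmk}\label{rmk:subdivide}
The \emph{grid}, by which we mean the standard Cayley graph of $\Z^2$, has stable intervals. Subdividing the edges of a $G$-graph into unit edges preserves stable intervals: apply the definition to the first and last original vertices of a geodesic.
\end{rmk}

The proof of the following proposition is a form of Cannon's cone type argument \cite{Can84}; compare \cite{NS95}.

\begin{prop}\label{prop:stable}
If $\Cay(G,S)$ has stable intervals, then its growth series is rational, its language of geodesics is regular and it is almost convex.
\end{prop}

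\begin{proof}
Let $R$ correspond to $K=3$, and put
\[ \delta(g,h)=|g|+|h|-|gh|,\qquad \delta'(g,h)=\max_{|c|\le R}\bigl(|g|-|gc|+|h|-|c^{-1}h|\bigr). \]
Then $\delta'\le\delta$, with equality when $\delta\le3$. As $h$ moves along a geodesic from the identity, $\delta'$ does not decrease and $\delta$ increases by at most $2$ at each step. Hence $\min(2,\delta)=\min(2,\delta')$. The \emph{type} $\tau_g=\min(2,\delta(g,\cdot))$ is therefore determined by the numbers $|g|-|gc|$ with $|c|\le R$, so there are finitely many types.

For $s\in S$ we have $|gs|=|g|+1$ if and only if $\tau_g(s)=0$. In that case
\[ \delta(gs,h)=\delta(g,sh)+\bigl(1+|h|-|sh|\bigr), \]
and the last term is nonnegative, so $\tau_g$ and $s$ determine $\tau_{gs}$. Thus the types are the states of an automaton that accepts the geodesics. The number of neighbours of $g$ of length $|g|-1$ is the number of $s$ with $\tau_g(s)=2$. Counting edges between consecutive spheres now gives a linear recurrence, with constant coefficients, for the numbers of elements of each type in the sphere of radius $n$. So the growth series is rational.

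Finally, let $|x|=|y|=n\ge R$ and $d(x,y)\le2$. Let $x'$ lie on a geodesic from $1$ to $x$, at distance $R$ from $x$. Then $\Delta(1,x',y)\le2$, so a geodesic from $1$ to $y$ contains a point $y'$ within $R$ of $x'$. The piecewise geodesic path through $x,x',y',y$ lies in the ball of radius $n$ and has length at most $4R+2$.
\end{proof}

\begin{defn}[See Sisto \cite{Sis18}]
A subset $A$ of a graph $X$ is \emph{contracting} if there are a map $\pi\colon X\to A$ and a constant $C$ such that $\pi$ moves points of $A$ by at most $C$, and every geodesic from $x$ to $y$ with $d(\pi x,\pi y)\ge C$ passes within $C$ of both $\pi x$ and $\pi y$. An isometry is \emph{contracting} if its orbits are contracting quasi-geodesics.
\end{defn}

This is equivalent to strong contraction, and $\pi$ is at bounded distance from nearest point projection \cite[Section~2]{ACT15}.

\section{Horoballs and convexity of planes}\label{sec:horoballs}

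The aim of this section is Theorem~\ref{thm:graph}, which provides the graph to which Theorem~\ref{thm:cayley} will be applied. We build one graph for each piece of the manifold and then glue.

Let $M$ be compact, orientable and irreducible, with incompressible boundary, and suppose that $M$ is neither a Seifert manifold nor a $\Sol$ manifold. By the JSJ decomposition and geometrization (see \cite{AFW15,Kap01}), $M$ can be cut along incompressible tori and one-sided Klein bottles into pieces of two kinds. The group of an \emph{atoroidal} piece is hyperbolic relative to the groups of its boundary tori. A \emph{Seifert} piece fibres over a hyperbolic orbifold with boundary. The lifts of the pieces and of the cutting surfaces to the universal cover are called \emph{chambers} and \emph{walls}, and they are the vertices and edges of a tree. When a wall separates two Seifert chambers, their fibres are independent in the stabilizer of the wall.

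\begin{defn}\label{def:nongeom}
Such an $M$ is \emph{non-geometric} if there is at least one cutting surface.
\end{defn}

Fix a non-geometric $M$ and let $G=\pi_1(M)$. The stabilizer $E$ of a wall has a subgroup $P\cong\Z^2$, of index at most two, that preserves its sides. Assign to each side an element of $P$, up to inversion, so that a Seifert side receives its fibre, the two elements are independent, and the assignment is $G$-equivariant. The translation action of $P$ on $P\otimes\Q$ extends to an affine action of $E$. Use coordinates in which the two elements are $(\kappa,0)$ and $(0,\kappa)$, where $\kappa$ is a sufficiently divisible integer, the same for all walls. Then $E$ preserves $\Z^2$ and acts properly and cocompactly on the grid. We call this grid the \emph{plane} of the wall. The boundary tori of $M$ that lie in atoroidal pieces are given arbitrary planes.

\begin{defn}
A \emph{gate map} with constant $C$ from a graph $Y$ to a subset $\Pi$ is a map $\pi\colon Y\to\Pi$ with $\Delta(x,\pi x,z)\le C$ for all $x\in Y$ and $z\in\Pi$.
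\end{defn}

\begin{rmk}\label{rmk:gate}
By the triangle inequality, a gate map satisfies $d(\pi x,\pi y)\le d(x,y)+C$, and a geodesic with both ends near $\Pi$ stays near $\Pi$.
\end{rmk}

For the atoroidal pieces we need two standard facts.

\begin{thrm}[{Dru\c{t}u and Sapir \cite[Sections 4, 5 and 8]{DS05}; Sisto \cite{Sis13}}]\label{thm:relhyp}
Let $H$ be a relatively hyperbolic group and $Y$ an $H$-graph. Assign equivariantly to each peripheral coset a subset of $Y$ on which its stabilizer acts cocompactly. There are constants $\sigma$ and $\sigma'$ with the following properties.
\begin{enumerate}
\item Nearest point projection to any of these subsets is a gate map with constant $\sigma$, and it sends each of the others to a set of diameter at most $\sigma$.
\item For every geodesic triangle, either some point is within $\sigma$ of all three sides, or the $\sigma$-neighbourhood of one of the subsets meets all three sides, and the two sides leaving any corner enter this neighbourhood at points at most $\sigma'$ apart.
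\end{enumerate}
\end{thrm}

The convexity statement in the next proposition is the theorem of Hoda and Krishna \cite{HK23}, with a grid as the top of each horoball. Rather than shrinking the top through successive levels, we lengthen all the other edges.

\begin{prop}\label{prop:atoroidal}
Let $H$ be the stabilizer of an atoroidal chamber. There is an $H$-graph $Y$ with stable intervals that equivariantly contains the planes of the chamber as disjoint convex subgraphs. Each plane has a gate map under which every other plane has bounded image. The constants are uniform.
\end{prop}

\begin{proof}
Let $\Pi_i$ represent the orbits of planes, with stabilizers $P_i$, and choose $p_i\in\Pi_i$. Take the disjoint union of the planes and a Cayley graph of $H$, and join each $h\in H$ to each $hp_i$ by an edge. Give length $w$ to all edges outside the planes. This is $Y$.

Let $\Pi=\Pi_i$ and let $\pi\colon H\to P_i$ be a nearest point projection in the Cayley graph. Define $r\colon Y\to\Pi$ to be the identity on $\Pi$, to send $h\in H$ to $\pi(h)p_i$, and to send each other plane $h\Pi_j$ to a single point of $r(hP_j)$. By Theorem~\ref{thm:relhyp}(1) for the Cayley graph, the ends of an edge outside the planes are sent to points at most $C$ apart in $\Pi$, where $C$ is independent of $w$. Fix $w\ge2C$. Then $r$ is $1$-Lipschitz, and it at least halves the length of any path with no edge in $\Pi$. So $\Pi$ is convex. Theorem~\ref{thm:relhyp}(1) for $Y$ provides the gate maps.

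Let $\Delta(x,m,y)\le K$, and apply Theorem~\ref{thm:relhyp}(2) to a triangle with these corners. Write $\gamma$ for the side from $x$ to $y$. In the first case $m$ is within $K+4\sigma$ of $\gamma$. In the second, let $u$ and $v$ be the first and last points of $\gamma$ within $\sigma$ of the given plane $\Pi$. Comparing entry points shows that $d(m,\Pi)$ and $\Delta(u,m,v)$ are bounded in terms of $K$. If a geodesic of length $\ell$ has its ends within $\sigma$ of $\Pi$ and has no edge in $\Pi$, then $\ell\le\ell/2+4\sigma$. So either $d(u,v)\le8\sigma$, and $m$ is near $u$, or $\gamma$ meets $\Pi$ within $8\sigma$ of each of $u$ and $v$. In the latter case we replace the part of $\gamma$ in $\Pi$ by a grid geodesic that passes near $m$.
\end{proof}

Now let $H$ be the stabilizer of a Seifert chamber, with fibre $f$. The quotient $H/\langle f\rangle$ is virtually free, so it acts properly and cocompactly on a tree $T$ without leaves, and its second cohomology with rational coefficients, twisted or not, vanishes. Hence $H$ acts on $\Q$ by maps $t\mapsto\pm t+c$, with $f$ translating by $\kappa$. As $\kappa$ is sufficiently divisible, this action preserves $\Z$.

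The stabilizer $P\le H$ of a wall has an axis $L\subset T$. Let $e\in P$ translate $L$ by $n(e)$ and $\Z$ by $t(e)$. In suitable coordinates $(\xi,\eta)$ on the plane of the wall, $e$ translates by
\[ \bigl(a_Ln(e),\ t(e)-b_Ln(e)\bigr), \]
where $a_L>0$. The numbers $a_L$ and $b_L$ are fixed rational multiples of $\kappa$, so we may take them to be integers. Lines in the plane with $\xi$ constant are \emph{fibre lines}, and lines with $\eta$ constant are \emph{horizontal}.

The axes of distinct walls overlap in at most $2r$ edges, for some $r$. A \emph{window} is an oriented geodesic segment of length $2r+1$ in $T$. A window in an axis $L$ has \emph{weight} $a_L$ and \emph{drift} $\pm b_L$, according to its orientation. All other windows have weight $1$ and drift $0$. Let $\alpha(u,v)$ and $\beta(u,v)$ be the total weight and drift of the windows in the oriented segment $[u,v]$. These are counting functions in the sense of Brooks \cite{Bro81}. We have $\alpha(u,v)\ge d_T(u,v)-2r$ and, if $c$ is the centre of the tripod spanned by $u,m,v$, then
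\begin{equation}\label{eq:tripod}
\begin{aligned}
\alpha(u,m)+\alpha(m,v)&=\alpha(u,v)+2\alpha(m,c)+O(1),\\
\beta(u,m)+\beta(m,v)&=\beta(u,v)+O(1).
\end{aligned}
\end{equation}

For $R>r$, let $\Omega_R$ be the graph whose vertices are the unoriented segments of length $2R$ in $T$, and in which each segment of length $2R+1$ is an edge joining its two subsegments. An oriented edge has as its length and drift the weight and drift of its central window. A segment can be slid along any line containing it, and any two lines share rays with a third, so $\Omega_R$ is connected.

\begin{lem}\label{lem:drift}
There are $R$ and $C$ with the following property. If a path in $\Omega_R$, from a segment with centre $u$ to a segment with centre $v$, has length $\ell$ and total drift $\theta$, then
\[ \ell\ \ge\ \alpha(u,v)+2\,|\theta-\beta(u,v)|-C. \]
\end{lem}

\begin{proof}
Let $R=2s+r$, with $s>r$ to be chosen. Orient the first segment and carry the orientation along the path, so that each step is forwards or backwards. Cut the path into \emph{stages}, ending a stage as soon as its net number of forward steps is $\pm s$. The last stage may be incomplete.

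Throughout a stage, the moving segment contains the part of its initial position within $s+r$ of the initial centre. All windows of the stage lie in this part. So the stage has the same drift as the direct slide along this part, and is at least as long. Replace each stage by that slide. Consecutive complete stages in the same direction then move the centre along a geodesic of $T$ and read every window of this geodesic. Consecutive complete stages in opposite directions read the same windows in opposite senses.

Suppose there are $k$ changes of direction among the complete stages. We can delete at least $k/2$ disjoint pairs of consecutive opposite stages. This removes length at least $ks$ and no drift. The remaining complete stages move the centre along at most $k+1$ geodesics of $T$, placed end to end. By \eqref{eq:tripod} there is a $C_1$, independent of $s$, with
\[ \ell\ge\alpha(u,v)+ks-C_1(k+1)-O(s),\qquad |\theta-\beta(u,v)|\le C_1(k+1)+O(s). \]
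The terms $O(s)$ account for the incomplete stage. Any $s\ge3C_1$ will do.
\end{proof}

\begin{prop}\label{prop:seifert}
There is an $H$-graph $Y$ with stable intervals that equivariantly contains the planes of the Seifert chamber as disjoint convex subgraphs. Each plane $\Pi$ has a gate map which sends any other plane $\Pi'$ into a bounded neighbourhood of a fibre line, and sends each horizontal line of $\Pi'$ to a bounded set. The constants are uniform.
\end{prop}

\begin{proof}
Let $\Omega=\Omega_R$ be given by Lemma~\ref{lem:drift}, and start with the vertex set $\Omega^{(0)}\times\Z$. Join $(\omega,t)$ to $(\omega,t+1)$ by a unit edge. For each edge of $\Omega$ from $\omega$ to $\omega'$ with drift $\theta$, join $(\omega,t)$ to $(\omega',t+\theta)$ by an edge of the same length. Now attach horoballs of depth $w$, as follows. If $\omega_j\subset L$ is the segment centred at the $j$th vertex of an axis $L$, join the vertex $(a_Lj,\eta)$ of the corresponding plane to $(\omega_j,\eta+b_Lj)$ by an edge of length $w$. This rule is $P$-equivariant, and we extend it $H$-equivariantly to obtain $Y$.

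Each vertex $x$ has coordinates $(u_x,t_x)\in T\times\Z$. For $(\omega,t)$ they are the centre of $\omega$ and $t$. For $(\xi,\eta)$ they are the $j$th vertex of $L$ and $\eta+b_Lj$, where $j=\lfloor\xi/a_L\rfloor$. Adding $1$ to $t$ and $\eta$ is an automorphism of $Y$ that moves each vertex along an edge, which we call a \emph{fibre edge}. Fibre edges can therefore be deleted from a path and reinserted anywhere along it. Put
\[ \varphi(x,y)=t_y-t_x-\beta(u_x,u_y). \]
By \eqref{eq:tripod}, we have $\varphi(x,m)+\varphi(m,y)=\varphi(x,y)+O(1)$.

A path that enters and leaves a plane can be shortened by sliding along the axis instead. So Lemma~\ref{lem:drift} applies, up to a bounded error at the ends, to any path of $Y$ once its fibre edges are deleted. It shows that a path from $x$ to $y$ whose fibre edges have signed count $\phi$ has length at least
\begin{equation}\label{eq:lower}
\alpha(u_x,u_y)+2|\varphi(x,y)-\phi|+|\phi|-O(1).
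\end{equation}
For paths in $\Omega^{(0)}\times\Z$ the error is independent of $w$. For $x,y$ in one plane, $\alpha(u_x,u_y)+|\varphi(x,y)|$ is the grid distance up to a bounded error. Hence an excursion from a plane is longer than the grid distance between its ends by at least $2w-O(1)$. We fix $w$ large enough to make the planes convex.

Sliding along a line through $u_x$ and $u_y$ gives an upper bound matching \eqref{eq:lower}. Thus
\begin{equation}\label{eq:dist}
d(x,y)=\alpha(u_x,u_y)+|\varphi(x,y)|+O(1),
\end{equation}
and every geodesic from $x$ to $y$ has $\phi=\varphi(x,y)+O(1)$.

Let $\Delta(x,m,y)\le K$, and take a geodesic from $x$ to $y$ with signed count $\phi$. By \eqref{eq:tripod} and \eqref{eq:dist}, $u_m$ is near some $c\in[u_x,u_y]$, and $\varphi(x,m)$ is near some integer $\phi_1$ between $0$ and $\phi$. Delete the fibre edges of the geodesic, and reinsert $\phi_1$ of them at the start and $\phi-\phi_1$ at the end. The result is a geodesic containing a vertex $m'$ with $u_{m'}=c$ and $\varphi(x,m')=\phi_1+O(1)$. By \eqref{eq:dist}, $m'$ is near $m$. So $Y$ has stable intervals.

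For a plane $\Pi$ with axis $L$, let $\pi x\in\Pi$ lie over the projection of $u_x$ to $L$ and satisfy $\varphi(x,\pi x)=0$. This is a gate map, by \eqref{eq:tripod} and \eqref{eq:dist}. Any other axis has bounded projection to $L$, and $\varphi$ is bounded on pairs of points of a horizontal line. The last assertion follows.
\end{proof}

A gate map controls distances only up to an additive error. The next lemma upgrades it to a statement about true geodesics.

\begin{lem}\label{lem:entry}
Let $Y$ be as in Proposition~\ref{prop:atoroidal} or~\ref{prop:seifert}, and let $\pi$ be the gate map to a plane $\Pi$. For all $x\in Y$ and $z\in\Pi$, some geodesic from $x$ to $z$ meets $\Pi$ at uniformly bounded distance from $\pi x$.
\end{lem}

\begin{proof}
By stability of intervals, some geodesic from $x$ to $z$ contains a vertex $x'$ near $\pi x$. Among the geodesics from $x'$ to $z$, let $\gamma$ reach $\Pi$ as early as possible. It stays in a bounded neighbourhood of $\Pi$, which has finitely many orbits of vertices under the stabilizer $P$. So it suffices to show that no two vertices of $\gamma$ that precede $\Pi$ are in the same orbit.

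Suppose that $\gamma(s')=e\gamma(s)$ are two such vertices, with $s<s'$ and $e\in P$. Since $e$ translates the convex grid $\Pi$,
\[ d(e^{-1}z,z)=\lim_{n\to\infty}\tfrac1n\,d(z,e^nz)\le s'-s. \]
Follow $\gamma$ until time $s$, then follow $e^{-1}\gamma$ from time $s'$ to its end, and then go to $z$ inside $\Pi$. This path is no longer than $\gamma$ and reaches $\Pi$ earlier, a contradiction.
\end{proof}

\begin{thrm}\label{thm:graph}
The fundamental group $G$ of a non-geometric $3$-manifold has a $G$-graph with stable intervals and a contracting element.
\end{thrm}

\begin{proof}
Take the graphs of Propositions~\ref{prop:atoroidal} and~\ref{prop:seifert}, one for each chamber and chosen equivariantly, and glue them along the planes of the walls. We obtain a $G$-graph $X$, and we refer to these subgraphs as chambers. Each plane of a wall separates $X$ and is convex on both sides, so the chambers are convex in $X$.

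Let $\Pi_1,\Pi_2,\Pi_3$ be consecutive planes along a geodesic of the dual tree, and let $\pi_i$ be the gate map to $\Pi_i$ from the chamber preceding it. Then $\pi_3\pi_2(\Pi_1)$ is uniformly bounded. This is clear if either of the two intervening chambers is atoroidal. If both are Seifert, it holds because the fibre lines of $\Pi_2$ for one chamber are its horizontal lines for the other.

For $x\in X$ and a plane $\Pi$, let $\Pi_1,\dots,\Pi_n=\Pi$ be the planes leading from a chamber of $x$ to $\Pi$. Call $\pi_n\cdots\pi_1(x)$ the \emph{gate} of $x$ in $\Pi$. We claim that Lemma~\ref{lem:entry} holds for these gates, with a uniform constant. If $n\le2$, apply the lemma $n$ times, using Remark~\ref{rmk:gate}. If $n\ge3$, any geodesic from $x$ to $\Pi$ meets $\Pi_{n-2}$. Apply the lemma twice from that point on, and use the boundedness of $\pi_n\pi_{n-1}(\Pi_{n-2})$.

Let $\Delta(x,m,y)\le K$. Choose chambers containing $x$, $m$ and $y$, and let $Y$ be their median in the dual tree. Let $x'=x$ if $x\in Y$, and otherwise let $x'$ be the gate of $x$ in the plane of $Y$ facing $x$. Define $m'$ and $y'$ likewise. A path between any two of $x,m,y$ meets $Y$. So some geodesic between them passes through vertices of $Y$ near the two corresponding primed points. It follows that
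\[ \Delta(x,m,y)=\Delta(x',m',y')+2d(m,m')+O(1). \]
Thus $m$ is near $m'$, and stability of intervals in $Y$ lets us reroute a geodesic from $x$ to $y$ so that it passes near $m'$.

Finally, let $g\in G$ translate a line of the dual tree, with planes $(\Pi_i)_{i\in\Z}$. Choose, $\langle g\rangle$-equivariantly, a gate $p_i\in\Pi_i$ of a point of $\Pi_{i-2}$ and a gate $q_i\in\Pi_i$ of a point of $\Pi_{i+2}$. Then $(p_i)$ is a quasi-geodesic and $d(p_i,q_i)$ is bounded. If a geodesic from $x\in\Pi_{i-2}$ to $y\in\Pi_{i+2}$ meets $\Pi_i$ at $z$, then
\[ d(x,y)\ge d(x,p_i)+d(p_i,z)+d(z,q_i)+d(q_i,y)-O(1), \]
so $z$ is near $p_i$. Send a point of $X$ to $p_i$ when its chamber projects to the line between $\Pi_i$ and $\Pi_{i+1}$. This map shows that $g$ is contracting.
\end{proof}

\section{A Cayley graph with stable intervals}\label{sec:cayley}

We will reduce the number of vertex orbits of a $G$-graph by identifying them. Identifying nearby vertices would create shortcuts that we cannot control. We therefore identify vertices at opposite ends of a long contracting path, so that each new shortcut lies at a bottleneck. We first collect the properties of contracting sets that we use.

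\begin{lem}[{See Sisto \cite{Sis18} and Yang \cite[Section~2]{Yan19}}]\label{lem:contracting}
Let $G$ be torsion-free and noncyclic, and let $X$ be a $G$-graph with a vertex $o$ and a contracting element.
\begin{enumerate}
\item For every $k$ there are contracting elements $f_1,\dots,f_k$ such that the sets $g\langle f_r\rangle o$, for distinct pairs $(r,g\langle f_r\rangle)$, have uniformly bounded projections to each other.
\item For large $n_1,\dots,n_k$, the path traced by $o$ along the word $f_1^{n_1}\cdots f_k^{n_k}$ is a contracting quasi-geodesic, with constants independent of the $n_r$.
\item The subpaths of a contracting quasi-geodesic are uniformly contracting, and are uniformly Hausdorff close to the geodesics joining their ends. Projection to a subpath coarsely factors through projection to the whole path.
\item If $A$ and $B$ are contracting and $x\in X$, then $\pi_A(x)$ is near $\pi_A(B)$ or $\pi_B(x)$ is near $\pi_B(A)$, with a bound that depends only on the contraction constants.
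\end{enumerate}
\end{lem}

With these in hand we return to Theorem~\ref{thm:cayley}.

\cayley*

\begin{proof}
Let $X$ be the given graph. By Remark~\ref{rmk:subdivide} we may assume that its edges have length one. The action on vertices is free. If it is transitive, then deleting loops and repeated edges leaves a Cayley graph. By induction it is enough to construct, when there are vertices $o$ and $o'$ in different orbits, a $G$-graph $X'$ with unit edges, fewer vertex orbits, stable intervals and a contracting element.

Take $f_1,\dots,f_{20}$ from Lemma~\ref{lem:contracting}. Let $N$ be large. Until $N$ is fixed, $O(1)$ denotes a bound independent of $N$. Choose $n_r$ with $d(o,f_r^{n_r}o)=N+O(1)$, and put $u=f_1^{n_1}\cdots f_{20}^{n_{20}}$. Let $J$ be the path traced by $o$ along this word, extended so as to end at $uo'$. It consists of twenty \emph{blocks}. Distances are additive along $J$ up to $O(1)$, so its ends are $20N+O(1)$ apart.

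Let $X'$ be obtained from $X$ by identifying $go$ with $guo'$ for every $g\in G$. Given $x,y\in X$, a geodesic of $X'$ between their images lifts to a sequence of geodesics
\[ [t_0,s_1],\ [t_1,s_2],\ \dots,\ [t_k,s_{k+1}] \]
of $X$, with $t_0=x$ and $s_{k+1}=y$. Here $s_i$ and $t_i$ are the ends of a translate $J_i$ of $J$, and the $J_i$ are distinct translates. We call them the \emph{jumps} of the geodesic.

\begin{claim}\label{claim:cross}
Each $J_i$ has a subpath $I_i$, with ends $N+O(1)$ apart, such that $x$ and $y$ project to within $O(1)$ of opposite ends of $I_i$.
\end{claim}

\begin{proof}[Proof of claim]
Define the \emph{position} of a point of $X$ to be the distance from $s_i$ to its projection to $J_i$. Let $a$ and $b$ be the positions of $t_{i-1}$ and $s_{i+1}$. Since our path is a geodesic of $X'$,
\[ d(t_{i-1},s_i)+d(t_i,s_{i+1})\le d(t_{i-1},s_{i+1}). \]
As $J_i$ is contracting, this gives $a+(20N-b)\le|b-a|+O(1)$. Hence $b-a\ge10N-O(1)$.

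Positions vary by at most $2N$ on any other translate of $J$. Otherwise, after translating, a subpath of $J$ with ends $2N-O(1)$ apart lies within $O(1)$ of $gJ$ for some $g\ne1$. This subpath contains pieces of diameter at least $N/3$ of two consecutive blocks. These lie in $h\langle f_r\rangle o$ and $h\langle f_{r+1}\rangle o$, where $h$ is a prefix of $u$. Each piece has a long overlap with one of the twenty blocks of $gJ$. For large $N$, Lemma~\ref{lem:contracting}(1) then shows that $g$ preserves both $h\langle f_r\rangle$ and $h\langle f_{r+1}\rangle$. So $g=1$, a contradiction.

Let $I_i$ be the part of $J_i$ between positions $a+4N$ and $a+5N$. Then $J_{i-1}$ projects near the start of $I_i$, and $J_{i+1}$ projects near its end. Also $x$ projects near the start of $I_1$. If $x$ projects near the start of $I_{i-1}$, which is far from the projection of $I_i$, then $x$ projects near the start of $I_i$ by Lemma~\ref{lem:contracting}(4). The bound obtained is the same at every step. The argument for $y$ is symmetric.
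\end{proof}

\begin{claim}\label{claim:near}
Let $I$ be a subpath of diameter at most $2N$ of $\langle f_1\rangle o$ or of a translate of $J$. If $d(\pi_Ix,\pi_Iy)\ge N/3$, then every geodesic of $X'$ from $x$ to $y$ passes within $50N$ of $I$.
\end{claim}

\begin{proof}[Proof of claim]
Suppose not, and let $\gamma$ be a geodesic of $X$ from $x$ to $y$. By Claim~\ref{claim:cross}, it contains a point $c_i$ within $O(1)$ of each $I_i$. Put $c_0=x$ and $c_{k+1}=y$. Each $c_i$ is within $21N$ of $s_i$ and $t_i$, and so more than $29N$ from $I$. It therefore comes before or after all points of $\gamma$ that are within $O(1)$ of $I$. Hence $\pi_Ic_i$ is within $O(1)$ of $\pi_Ix$ or of $\pi_Iy$.

For some $i$, the first alternative holds for $c_i$ and the second for $c_{i+1}$. Geodesics from $c_i$ to $t_i$ and from $c_{i+1}$ to $s_{i+1}$ stay far from $I$. So $t_i$ and $s_{i+1}$ have projections at least $N/3-O(1)$ apart, and $[t_i,s_{i+1}]$ passes within $O(1)$ of $I$. This is a contradiction.
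\end{proof}

Now fix $N$. Suppose that $x$ and $y$ have distant projections to $\langle f_1\rangle o$ in $X$. Applying Claim~\ref{claim:near} to subpaths adjacent to these projections, we see that every geodesic of $X'$ from $x$ to $y$ passes near both. So $f_1$ is contracting in $X'$. The two claims also give an $R$ such that, in any geodesic triangle of $X'$, every jump of one side occurs within $R$ of one of the other sides.

Let $\Delta(x,m,y)\le K$ in $X'$. Let $\gamma$ be a geodesic from $x$ to $y$, of length $\ell$, and let $\omega$ be a concatenation of geodesics from $x$ to $m=\omega(\tau)$ and from $m$ to $y$. We may assume $\tau\le\ell$, since otherwise $m$ is within $K$ of $y$. Call a time $s\in[0,\ell]$ \emph{marked} if $s\in\{0,\ell\}$, if $\gamma$ jumps at $s$, or if $\omega$ jumps at $s$ and $|s-\tau|>R+K$. A jump of the last kind is not within $R$ of the other half of $\omega$, so it is within $R$ of $\gamma$. Thus $\gamma(s)$ and $\omega(s)$ are boundedly close at every marked time.

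Let $s\le\tau\le s'$ be the nearest marked times. Then $\gamma|_{[s,s']}$ lifts to a geodesic $[p,q]$ of $X$, while $\omega|_{[s,s']}$ has the same length, nearby ends and boundedly many jumps. So $\Delta(p,\tilde m,q)$ is bounded in $X$ for a lift $\tilde m$ of $m$. Replacing $[p,q]$ by a geodesic of $X$ that passes near $\tilde m$ gives a geodesic of $X'$ from $x$ to $y$ that passes near $m$.
\end{proof}

\nongeom*

\begin{proof}
The group is torsion-free, since the manifold is aspherical, and it contains $\Z^2$. Apply Theorem~\ref{thm:graph}, Theorem~\ref{thm:cayley} and Proposition~\ref{prop:stable}.
\end{proof}

\section{Geometric manifolds and the proof of the main result}\label{sec:main}

The groups of Seifert and $\Sol$ manifolds that remain have no contracting elements, and we count their balls directly. We begin with Seifert manifolds over hyperbolic orbifolds. The use of extremal lifts below goes back to Neumann and Reeves \cite{NR97}.

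\begin{prop}\label{prop:extension}
Let $\langle z\rangle$ be an infinite cyclic normal subgroup of $G$ with hyperbolic quotient $Q$, and let $S_0\subset G$ be a finite symmetric set whose image generates $Q$. Suppose there is an integer $C$ such that every word $w$ in $S_0$ equals $z^iw_0$ in $G$, for some word $w_0$ that is geodesic in $Q$ and some $|i|\le C(|w|-|w_0|)$. Then $G$ has rational growth.
\end{prop}

\begin{proof}
By the linear isoperimetric inequality, there is an $N\ge1$ such that two geodesic words for $q\in Q$ differ in $G$ by some $z^i$ with $|i|\le N|q|$. So
\[ I(q)=\{z^jw : w\text{ a geodesic word for }q,\ |j|\le N|q|\} \]
is an interval in the coset $q$, which we order by $g<zg$. Let
\[ S=\{z^js: s\in S_0,\ |j|\le N\}\cup\{z^j:|j|\le N+C\}. \]
The elements of $S$-length at most $n$ are the $z^jw$ with $|w|\le n$ and $|j|\le N|w|+(N+C)(n-|w|)$. By hypothesis we may take $w$ geodesic. Hence the ball of radius $n$ has
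\[ \sum_{|q|\le n}\bigl(\#I(q)+2(N+C)(n-|q|)\bigr) \]
elements. As $Q$ has a rational growth series, it suffices to show that $\sum_q\#I(q)\,\zeta^{|q|}$ is rational.

By hyperbolicity there is an $R$ such that, whenever $|qa|=|q|+|a|$,
\begin{equation}\label{eq:cone}
I(qa)=\bigcup I(qc)\,I(c^{-1}a),
\end{equation}
the union being over the $c$ with $|c|\le R$, $|qc|=|q|$ and $|c^{-1}a|=|a|$. Let $q^+$ and $q^-$ be the ends of $I(q)$, and let $\tilde c$ be a geodesic word for $c$. Then $q^+\tilde c$ has $S$-length at most $|qc|+R$, so it exceeds $(qc)^+$ by at most $R(N+C)$. The same holds with $q$ and $qc$ exchanged, and for the lower ends. Thus the elements $(q^\pm)^{-1}(qc)^\pm$ lie in a fixed finite set.

By \eqref{eq:cone}, these elements, the cone type of $q$ and the action of $q$ on $\langle z\rangle$ determine the function $a\mapsto\#I(qa)-\#I(q)$ on the cone of $q$. So there are finitely many such functions, and the function for $q$ determines that for $qs$ whenever $|qs|=|q|+1$. Adjoin them to the states of the shortlex automaton of $Q$ \cite{ECHLPT}. Then $\#I(q)-1$ is a sum of weights attached to the transitions, and its generating function is rational.
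\end{proof}

\begin{cor}\label{cor:seifert}
Let $M$ be a compact orientable Seifert manifold with hyperbolic base. If $\partial M\ne\emptyset$, then $\pi_1(M)$ has rational growth. If $M$ is closed, then a finite index subgroup does.
\end{cor}

\begin{proof}
If $\partial M\ne\emptyset$, the base group $Q$ is a free product of cyclic groups. Generate it by the nontrivial elements of the finite factors and the generators of the infinite ones. Every nongeodesic word then has a nongeodesic subword of length two, so Proposition~\ref{prop:extension} applies.

If $M$ is closed, pass to a cover that is an oriented circle bundle, of Euler number $e$, over a closed orientable surface of odd genus $g\ge5$. Glue two polygons according to the words
\begin{align*}
A&=x_0x_1\cdots x_{2g-1},\\
B&=x_0^{-1}\cdots x_{g-1}^{-1}\;y\;x_{g+2}^{-1}\cdots x_{2g-1}^{-1}\;x_g^{-1}\;y^{-1}\;x_{g+1}^{-1}.
\end{align*}
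Going around a vertex, the initial end of $x_i$ is followed, among such ends, by that of $x_{i+2}$, with indices mod $2g$, apart from the four exceptions
\[ g-1\mapsto g+2,\qquad 2g-1\mapsto g+1,\qquad g+1\mapsto1,\qquad g\mapsto g+3. \]
As $g$ is odd, this is a single cycle. So the surface has one vertex, and it is orientable of genus $g$. The bundle group is generated by the $x_i$, $y$ and a central element $z$, with relations $A=z^{(g+1)e}$ and $B=z^{-ge}$.

Join the midpoints of opposite sides of each polygon. The resulting curve leads from $x_i$ with $i<g$ through $B$, and then through $A$, to the $x_j$ with $j<g$ and $j\equiv i+2\pmod g$. When $i=g-1$ it passes through $B$ twice, by way of $y$. As $g$ is odd, we obtain a single closed curve, which crosses $A$ exactly $g$ times and $B$ exactly $g+1$ times. The exponents of $z$ in the faces along it sum to zero. Their sums over any run of consecutive faces along a lift of the curve are therefore bounded by a constant $C$.

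The universal cover is a $C'(1/6)$ complex. By Wise \cite[Section~3]{Wis04}, each lift of the curve separates it, and the strip of faces along the lift is convex. An edge path that crosses no lift twice is thus a geodesic. In a nongeodesic path, take a shortest subpath whose first and last edges cross the same lift. The part between these edges is a geodesic, so it runs along one side of the strip. Replacing the subpath by the other side shortens the path by $2$, and changes its value by $z^i$ with $|i|\le C$. So Proposition~\ref{prop:extension} applies again.
\end{proof}

Next we turn to $\Nil=\R^2\times\R$, with product $(v,t)(v',t')=(v+v',t+t'+\frac12\det(v,v'))$. Its isometry group is $\Nil\rtimes O(2)$, where $\phi\in O(2)$ acts by $(v,t)\mapsto(\phi v,t\det\phi)$ \cite{Sco83}.

\begin{lem}\label{lem:nil}
Let $G\le\Nil\rtimes O(2)$ be the group of a closed $\Nil$ manifold. After conjugating $G$, the orbit $\Gamma=G\cdot1$ is a lattice in $\Nil$ that is invariant under the linear parts of $G$.
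\end{lem}

\begin{proof}
Let $H=G\cap\Nil$, with centre $\langle z\rangle$. The quotient $Q=G/\langle z\rangle$ is a wallpaper group. It has no reflections, since a lift of a reflection reverses a fibre and so fixes a point. Thus $Q$ preserves orientation or is of type $pg$ or $pgg$. Put the origin on a glide axis in type $pg$, and otherwise at a rotation centre of maximal order, if there is one. Let $G^+$ be the preimage of the orientation preserving subgroup of $Q$. Then $\Gamma^+=G^+\cdot1$ is the product of $H$ with a discrete central subgroup, so it is a lattice.

Suppose that $g=(u,\phi)\in G\setminus G^+$. In type $pg$, let $g$ project to a shortest glide along the chosen axis. Then $u^2$ projects into the translation lattice of $Q$. Conjugating by the centre of $\Nil$ fixes $G^+$ and changes the height of $u$ arbitrarily, so we may assume that $u^2\in H$.

We claim that $u$ normalizes $\Gamma^+$. In type $pgg$, a lift of the half-turn about the origin has as its square an odd power of $z$, because $G$ is torsion-free. So $z^{1/2}\in\Gamma^+$, and $[u,H]\subset\langle z^{1/2}\rangle$. In type $pg$, the group $H$ is generated by $g^2$, $z$ and an element $b$ with $gbg^{-1}=b^{-1}z^e$. Then $[g^2,b]=z^{-2e}$, so $[u,b]=z^{-e}$, while $u$ commutes with $g^2$. This proves the claim.

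Since $\phi(H)=u^{-1}Hu$, we get $\phi(\Gamma^+)=\Gamma^+$. Hence $\Gamma=\Gamma^+\cup u\Gamma^+$ is a lattice. Any $(u',\phi')\in G$ has $u'\in\Gamma$ and $u'\phi'(\Gamma)=\Gamma$, so $\phi'(\Gamma)=\Gamma$.
\end{proof}

As in earlier work on the Heisenberg group \cite{Sto96,DS19}, we count by maximizing enclosed area.

\begin{prop}\label{prop:nil}
The group $G$ of a closed $\Nil$ manifold has rational growth.
\end{prop}

\begin{proof}
Let $\Gamma$ be as in Lemma~\ref{lem:nil}, with centre $\{0\}\times\epsilon\Z$. By the classification of finite subgroups of $\mathrm{GL}_2(\Z)$, the projection of $\Gamma$ to $\R^2$ has a basis for which the linear parts of $G$ preserve either $D=\{\pm e_1,\pm e_2\}$ or $D=\{\pm e_1,\pm e_2,\pm(e_1+e_2)\}$. For large $N$, let $S=\{(v,t)\in\Gamma: v\in D,\ |t|\le N\}$. Then $G$ acts simply transitively on $\Cay(\Gamma,S)$, which is therefore a Cayley graph of $G$. For $n\ge2$ its ball of radius $n$ is $S^n\sqcup S^{n-1}$ in the first case and $S^n$ in the second. So it suffices to count $S^n$.

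Let $\Lambda=\{\delta\in\Z^D:\sum\delta_v=0,\ \sum\delta_vv=0\}$. We use the fact that a subgroup of $\Z^m$ has a \emph{Graver basis}: a finite subset such that each element is a sum of members of the subset that agree with it in sign, weakly, in every coordinate and with each other. It follows that two words in $D$ with the same length and sum are related by moves that alter subwords of bounded length without changing their length or sum. Each move changes the enclosed signed area by a bounded amount. For large $N$, the elements of $S^n$ over a point $y$ therefore form a progression of step $\epsilon$. Let $F(y,n)$ be its greatest height. Its least height is $-F(-y,n)$, so
\[ \#S^n=\sum_y\bigl(1+2F(y,n)/\epsilon\bigr), \]
the sum being over the projection of $S^n$.

Consider the words that use each $v\in D$ exactly $k_v$ times, where $\sum k_v=n$ and $\sum k_vv=y$. The enclosed area is greatest when the sides $k_vv$ and $-y$ form a convex counterclockwise polygon. Partition the plane into half-open sectors along the directions in $D$. For $-y$ in a fixed sector the order of the sides is fixed, so $F(y,n)$ is the maximum of a fixed quadratic polynomial $q(k)$ over these $k\in\N^D$.

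On $\Lambda$, the quadratic part of $q$ is the signed area of the closed polygon with signed side lengths $\delta_1,\delta_2,\dots$. Up to a positive factor this is $-\delta_1^2$ for the square, and it is $\frac19(\delta_1+\delta_3+\delta_5)^2-\delta_1^2-\delta_3^2-\delta_5^2$ for the hexagon. So it has the form $-\sum c_il_i(\delta)^2$, with $c_i>0$ and integral linear forms $l_i$.

We now apply the test set argument of \cite{MSW04}. Take a Graver basis of $\{(\delta,(l_i(\delta))_i):\delta\in\Lambda\}$. If $k$ and $k+\delta$ lie in $\N^D$ and $\delta=\sum_j\delta^j$ is the corresponding decomposition, then each $k+\delta^j$ lies in $\N^D$ and
\[ q(k+\delta)-q(k)\le\sum_j\bigl(q(k+\delta^j)-q(k)\bigr). \]
So $k$ is a maximizer if and only if no basis element improves it. Each difference $q(k+\delta^j)-q(k)$ is affine in $k$, with values in $\epsilon\Z$. Hence the set of lexicographically least maximizers is definable in Presburger arithmetic, and it is a finite disjoint union of translates of finitely generated free commutative monoids \cite{Woo15}. The sum of $(1+2q(k)/\epsilon)\zeta^{\sum k_v}$ over such a set is rational.
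\end{proof}

For $\Sol$ we follow Putman \cite{Put06} in reading an element level by level, rather than letter by letter. A large generating set removes the need to pass to a subgroup.

\begin{prop}\label{prop:sol}
The group $G$ of a closed orientable $\Sol$ manifold has rational growth.
\end{prop}

\begin{proof}
The group $G$ has a normal subgroup $\Z^2$ with infinite cyclic or infinite dihedral quotient. Each element is uniquely of the form $g=vt^h\rho$, where $v\in\Z^2$, the element $t$ acts on $\Z^2$ by a hyperbolic matrix $B$, and $\rho$ is either $1$ or a fixed lift of a reflection. Call $h$ the \emph{level} of $g$. Let $\lambda>1$ be the spectral radius of $B$, and write $v=v^u+v^s$ for the decomposition into expanding and contracting parts. Let $[a,b]$ be the least integer interval containing $0$ and $h$ such that $|v^u|\le\lambda^b$ and $|v^s|\le\lambda^{-a}$.

There is a finite set $D\subset\Z^2$, containing $0$ and independent of $g$, such that $v=\sum_{j=a}^bB^jd_j$ with $d_j\in D$. Indeed, choose $v_j$ so that $B^{-j}v_j$ is a lattice point nearest to $B^{-j}v^s$. Then $B^{-a}v_a$, $B^{-j}(v_{j+1}-v_j)$ and $B^{-b}(v-v_b)$ are all bounded. Let $S$ consist of $D$, $Dt^{\pm1}$, the possible values of $\rho$, and their inverses. Walking once through the levels in $[a,b]$ gives
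\begin{equation}\label{eq:sol}
|g|_S\le2(b-a)-|h|+2.
\end{equation}

A letter of $S$ read at level $j$ changes the level by at most one, and adds to $v$ a vector $B^jc$ with $c$ in a fixed finite set. If a word $w$ for $g$ visits the levels $[a',b']$, define its \emph{excess} to be $e=|w|-2(b'-a')+|h|\ge0$. At most $e+4$ letters are read at each level, so
\[ b-b'\le\log_\lambda(e+4)+O(1),\qquad a'-a\le\log_\lambda(e+4)+O(1). \]
Together with \eqref{eq:sol}, this shows that geodesics have excess at most some constant $E$, and that their ranges $[a',b']$ are within bounded distance of $[a,b]$. There is thus a $C$ such that the range of a geodesic for $g$ lies in the $C$-neighbourhood of the range of any word for $g$ of excess at most $E$.

A word of excess at most $E$ consists of boundedly many runs, each ascending, descending, or a single letter that keeps the level. Encode it as a string indexed by the levels it visits, with one track for each run. Record each letter, together with the current $\rho$, at the level where it is read, and mark the levels $0$ and $h$. These strings form a regular language $\mathcal L$, and a finite automaton can compute the excess.

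Align two such strings at level $0$. An automaton can decide whether they represent the same element. To see this, note that if $\sum B^ic_i=0$ with the $c_i$ bounded, then the carries
\[ \sum_{i<j}B^{i-j}c_i=-\sum_{i\ge j}B^{i-j}c_i\in\Z^2 \]
are bounded: the left side bounds their expanding part and the right side their contracting part. If, moreover, the range of the second string lies in the $C$-neighbourhood of that of the first, an automaton can compare the lengths of the two words, using the definition of excess.

Discard from $\mathcal L$ each string for which there is such a second string whose word is shorter, or is equally long and has a lexicographically smaller encoding. What remains is a regular language that encodes exactly one geodesic for each element of $G$. Word length is a sum of weights of the symbols of the encoding, so the growth series is rational.
\end{proof}

All the cases can now be assembled.

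\main*

\begin{proof}
After passing to a double cover we may assume that $M$ is orientable. By the prime decomposition and the loop theorem, $\pi_1(M)$ is a free product of finitely many groups $G_i$. Each is infinite cyclic or is the group of a compact orientable irreducible manifold $M_i$ with incompressible boundary, and the closed $M_i$ are prime summands of $M$. The growth series of a free product, for the union of generating sets of its factors, satisfies $1/F-1=\sum_i(1/F_i-1)$. So rational growth is preserved by free products.

Virtually abelian groups have rational growth \cite{Ben83}, as do groups hyperbolic relative to virtually abelian subgroups \cite{Can84,NS95,AC16}. By geometrization, every other $M_i$ is non-geometric, is a closed $\Nil$ or $\Sol$ manifold, or is Seifert with hyperbolic base. Apply Theorem~\ref{thm:nongeom}, Propositions~\ref{prop:nil} and~\ref{prop:sol}, and Corollary~\ref{cor:seifert}. We find that each $G_i$ has a finite index subgroup $H_i$ with rational growth, and that $H_i=G_i$ unless $M_i$ is a closed Seifert manifold with hyperbolic base. This proves the second statement.

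For the first, take a set of cardinality $\prod_i[G_i:H_i]$, and let each $G_i$ act on it as on a disjoint union of copies of $G_i/H_i$. The stabilizer of a point has finite index in $\pi_1(M)$. By the Kurosh subgroup theorem it is a free product of finitely many copies of the $H_i$ and a finitely generated free group, so it has rational growth.
\end{proof}

\end{document}
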